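# Quantum cohomology of moduli spaces of bundles of arbitrary rank on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit generators and relations for the small quantum cohomology of the moduli space of stable bundles on a curve, for every genus $g\ge2$ and all coprime ranks and degrees. The ring was previously known only in rank two. We show that it is a twisted cocenter of the cohomological Hall algebra of the curve, and that its spectrum is the solution set of a polynomial Pell equation on the $SU(n)$ Seiberg–Witten curve. As a consequence, the quantum cohomology analogue of the Daemi–Xie eigenvalue conjecture is false.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge 2$. Let $n\ge2$ and $d>0$ be coprime, and let $M$ be the moduli space of stable rank $n$ bundles with a fixed determinant of degree $d$. It is a Fano manifold with $\operatorname{Pic}M=\mathbb Z\Theta$ and $c_1(M)=2\Theta$ [DN]. Write $QH^*(M)=(H^*(M)[q],\star)$, where $q^k$ records curves of $\Theta$-degree $k$. Coefficients are complex, and the *degree* of a class means half its cohomological degree. Thus $\deg q=2$.

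### Previous results

Atiyah and Bott [AB] found generators of $H^*(M)$. Jeffrey and Kirwan [JK] proved Witten's formulas [Wi] for all their intersection numbers. Mumford's relations are complete in rank two [Ki] but not in higher rank. Complete sets of relations were found by Earl [E] in rank three, and in general by Earl and Kirwan [EK], using auxiliary moduli spaces of all lower ranks.

The quantum ring was known only for $n=2$. It was predicted in [BJSV], computed for $g=2$ by Donaldson [D], and determined for all $g$ by Muñoz [M], building on work of Siebert and Tian. The $PGL_2$ version is in [DJT].

In every rank, $QH^*(M)$ is expected to describe the $U(n)$ instanton Floer homology of $S^1\times C$. For $n=3$, Daemi and Xie [DX, Conj. 7.3] conjectured the spectrum of the Floer ring. Daemi, Iida and Scaduto [DIS] determined its "simple type" part.

### New results

Let $1,e_1,\dots,e_{2g},\omega$ be a standard basis of $H^*(C)$, and put $K=(2g-2)\omega$. Twist the universal bundle formally so that $c_1=d\omega$. The Atiyah–Bott generators are defined by
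$$c_r=a_r+\sum_j b_r^je_j+f_r\omega\qquad(2\le r\le n).$$
Let $\mathbb A$ be the free graded-commutative algebra on these symbols. Put
$$\mathbf T(x)=x^n+c_1x^{n-1}+\dots+c_n,\qquad T(x)=x^n+a_2x^{n-2}+\dots+a_n,$$
$$\mathfrak q=(-q)^n,\qquad \Delta=T^2-4\mathfrak q,\qquad y=\tfrac12(T+\sqrt\Delta),\qquad \bar y=\tfrac12(T-\sqrt\Delta).$$
All series are expanded at $x=\infty$, with $\sqrt\Delta=x^n+\cdots$. The curve $y+\mathfrak q/y=T(x)$ is the Seiberg–Witten curve of pure $SU(n)$ gauge theory [KLTY].

Take auxiliary odd variables $\xi_1,\dots,\xi_{2g}$, and put $\eta=\sum\xi_je_j$ and $\delta=\mathbf T(x+\eta)-T(x)$. Define $\psi=x^{n(g-1)+d}(1+O(1/x))$ by
$$\frac{\psi'}{\psi}=(g-1)\frac{\Delta'}{2\Delta}+\int_C\Big(\frac{\delta}{\sqrt\Delta}-\frac{T\delta^2}{2\Delta^{3/2}}\Big),\tag{1}$$
and set
$$\bar\psi=c\,\Delta^{g-1}/\psi,\qquad c=(-1)^{n(g-1)}(-q)^d .$$

**Theorem A.** *There is a surjective homomorphism of graded $\mathbb C[q]$-algebras $\kappa:\mathbb A[q]\to QH^*(M)$. It sends each generator to the class of the same name, except that for $g=2$ the image of $a_n$ may be corrected by a multiple of $q$. After inverting $q$, a complete set of relations is:*
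$$\boxed{\ \psi+\bar\psi\ \text{ and }\ y\psi+\bar y\bar\psi\ \text{ are polynomials in }x.\ }$$
*That is, the kernel is generated by the coefficients of the monomials $x^{-i}\xi^I$, $i>0$, in these two series.*

Since $QH^*(M)$ is free over $\mathbb C[q]$, the kernel of $\kappa$ itself is the $q$-saturation of this ideal. Setting $q=0$ in the saturation gives the classical ring. The boxed relations reduce at $q=0$ to Mumford relations. So Mumford's conjecture, which fails classically for $n>2$, has a quantum form that holds in every rank.

The relations also determine the invariants. A $\mathbb C[q]$-linear map $\mathbb A[q]\to\mathbb C[q]$ of degree $-\dim M$ that kills the ideal factors through $QH^*(M)$, so it is a scalar multiple of $P\mapsto\int_M\kappa(P)$. The $q^0$ term of this functional is the one computed in [JK].

Theorem A comes from a structural statement. Let $(\bigoplus_\alpha H_\alpha,*)$ be the cohomological Hall algebra of coherent sheaves on $C$, recalled in §2. Put $\nu=(n,d)$ and $\theta(r,e)=ne-rd$. For $a\in H_\alpha$ and $b\in H_\beta$ with $\alpha+\beta=\nu$, define
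$$[a,b]=a*b-(-1)^{|a||b|}q^{\theta(\alpha)}\,b*a,$$
where $|a|$ is the parity of $a$.

**Theorem B.** *$QH^*(M)$ is the quotient of the ring $H_\nu[q]$ by the classes $[a,b]$ with $\theta(\alpha)>0$ and the Künneth components $a_1,b_1^j$ of the first Chern class.*

Now fix $q\in\mathbb C^*$. The *spectrum* is the set of simultaneous eigenvalues of quantum multiplication.

**Theorem C.**

1. *The spectrum is in bijection with the triples $(T,U,V)$ of monic complex polynomials of degrees $n,\ ng+d,\ n(g-1)+d$, with $T=x^n+O(x^{n-2})$, such that*
$$U^2-(T^2-4\mathfrak q)V^2=-4c\,(T^2-4\mathfrak q)^g .$$
*The eigenvalue of $c_1(M)\star$ is $2n$ times the sum of the roots of $V$.*

2. *Exactly $(2g-1)^{n-1}$ solutions have $T$ of Chebyshev type, meaning $T(w+\Lambda^2/w)=w^n+\Lambda^{2n}/w^n$ with $\Lambda^{2n}=\mathfrak q$. They are indexed by $k\in\mathbb Z^{n-1}$ with $|k_j|\le g-1$. If $|k_j|=g-1$ for all $j$, the simultaneous generalized eigenspace is one-dimensional.*

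3. *For $(n,d)=(3,1)$, $q=1$ and every $g\geq2$, there are other solutions, with $a_2=1/3$ and $c_1(M)=\pm4i$.*

Part 2 is the quantum cohomology counterpart, in every rank, of the eigenvalue results of [DIS]. For $n=3$ and $q=1$, the Chebyshev points are those with $a_2^3=27$ and $a_3=0$. The Daemi–Xie conjecture says that the Floer ring has no other eigenvalues. Part 3 disproves the corresponding statement for $QH^*(M)$. We do not prove the expected isomorphism with Floer homology.

### Method

A quasimap from $\mathbb P^1$ to $M$ is a sheaf on $C\times\mathbb P^1$. An elementary modification along a fibre exchanges a subsheaf with its quotient, and this produces the commutators $[a,b]$ (§3).

In §4 we compare quasimaps with stable maps. That argument adapts Woodward's scaled curves [Wo] and the wall-crossing methods of [CK, Z]. Quasimaps to moduli of sheaves were developed by Nesterov [Nes].

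In §5 we reduce to commutators with sheaves of rank at most one and compute them. Theorem C is proved in §6.

All moduli spaces carry their natural derived structures. When these are quasi-smooth they define virtual classes [STV].

## 2. The Hall algebra

Let $\mathrm{Coh}_\alpha$ be the smooth connected stack of coherent sheaves on $C$ of rank and degree $\alpha=(r,e)$, and put $H_\alpha=H^*(\mathrm{Coh}_\alpha)$. We use two known facts.

* For $r>0$, the ring $H_\alpha$ is freely generated by the positive-degree Künneth components $a_i,b_i^j,f_i$ of all Chern classes of the universal sheaf [H].
* Restriction from $\mathrm{Coh}_\alpha$ to the semistable locus is surjective on cohomology. The tensor product map $M\times\mathrm{Jac}\times B\mathbb G_m\to \mathrm{Coh}^{ss}_\nu$ is an isomorphism on cohomology [AB].

Let $\mathfrak F_{\alpha,\beta}$ be the stack of exact sequences $0\to F\to E\to G\to0$ with $F,G$ of classes $\alpha,\beta$. It is a vector bundle stack over $\mathrm{Coh}_\alpha\times\mathrm{Coh}_\beta$, so its cohomology is $H_\alpha\otimes H_\beta$. The map to $\mathrm{Coh}_{\alpha+\beta}$ is a relative Quot scheme, with relative tangent complex $R\mathrm{Hom}(F,G)$. Pushforward along it defines an associative product $*$, which raises degree by $-\chi(F,G)$; see [KS, JL]. When $\alpha+\beta=\nu$,
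$$-\chi(F,G)=\theta(\alpha)+r(n-r)(g-1).\tag{2}$$

By the projection formula, $H_\alpha*H_\beta$ is an ideal for the cup product. So is the span of the $[a,b]$ for fixed $\alpha$. If $\beta$ has positive rank, we can write $b(G)=b(E-F)$ in terms of Chern classes. The latter ideal is then generated by the classes $[a,1]$.

**Lemma 1.** *The kernel of $H_\nu\to H^*(\mathrm{Coh}^{ss}_\nu)$ is $\sum_{\theta(\alpha)>0}H_\alpha*H_{\nu-\alpha}$.*

*Proof.* This is standard; compare [FR] for quivers. The classes in the sum are supported on the unstable locus.

Conversely, order the Harder–Narasimhan strata so that initial unions are open, giving torsion sheaves infinite slope. Suppose $P$ vanishes on the union $U$ of the strata preceding an unstable stratum $Z$ of type $(\alpha_1,\dots,\alpha_s)$. On $U\cup Z$ it is the Gysin image of a class in $H^*(Z)=\bigotimes H^*(\mathrm{Coh}^{ss}_{\alpha_i})$. Lift this class to $\bigotimes H_{\alpha_i}$.

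The stack of flags of this type maps onto $\overline Z$, isomorphically over $Z$. So the Hall product of the lift agrees with $P$ on $U\cup Z$. It lies in the stated sum because $\theta(\alpha_1)>0$. Subtract it and continue. Only finitely many strata have codimension at most $\deg P$, so the process ends. ∎

**Lemma 2.** *Over $\mathbb C[q^{\pm1}]$, the ideal of all $[a,b]$ is generated by the $[a,1]$ with $a\in H_{(0,1)}$ or $a\in H_{(1,e)}$, $e\in\mathbb Z$.*

*Proof.* These spaces generate the Hall algebra. Indeed, the image of $H_{(0,1)}^{\otimes m}$ in $H_{(0,m)}$ is an ideal containing $1*\dots*1=m!$.

For $r\ge2$ and $e'\ll0$, the ideal $H_{(1,e')}*H_{(r-1,e-e')}$ also contains $1$. This can be checked at one vector bundle. Its line subsheaves of degree $e'$ form a projective bundle over $\mathrm{Pic}^{e'}$ of the expected dimension, and the point class of that projective bundle comes from $H_{(1,e')}$.

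Now apply the identity
$$[a*a',b]=[a,a'*b]\pm q^{\theta(\alpha)}[a',b*a]\qquad(a\in H_\alpha).\qquad∎$$

## 3. Quasimaps and modifications

By coprimality, some determinant-of-cohomology line bundle $\lambda$ on $\mathrm{Coh}_\nu$ has weight one for scalar automorphisms. Let $\mathfrak X$ be the fibre of
$$(\det,\lambda):\mathrm{Coh}_\nu\to\mathrm{Pic}^d\times B\mathbb G_m$$
over the chosen determinant. It is a smooth stack whose stable locus is $M$.

Extend $\Theta$ to $\mathfrak X$ as $\det R\Gamma(E\otimes V_0)^{-1}$, where $V_0$ has rank $n$ and degree $n(g-1)-d$. Up to trivial summands, $T_{\mathfrak X}=-R\mathrm{Hom}(E,E)$ in K-theory. Riemann–Roch gives $c_1(T_{\mathfrak X})=2c_1(\Theta)$.

A *quasimap* from a nodal curve $\Sigma$ is a map $f:\Sigma\to\mathfrak X$ that lands in $M$ away from finitely many smooth points, called its *base points*. Its degree is $\deg f^*\Theta$. It is given by a sheaf $E$ on $C\times\Sigma$, flat over $\Sigma$. Let $f^{\rm reg}:\Sigma\to M$ be the morphism that agrees with $f$ away from the base points.

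**Lemma 3.** *Let $S$ be a regular integral two-dimensional scheme and $s\in S$ a point of codimension two. A map $S\setminus s\to\mathfrak X$ sending the generic point into $M$ extends uniquely to $S$.*

*Proof.* The corresponding sheaf $E$ is torsion-free. Let $j:C\times(S\setminus s)\to C\times S$ be the inclusion. Then $j_*E$ is coherent, because it embeds in a reflexive extension of $E^{\vee\vee}$.

The local cohomology of $j_*E$ along $C\times s$ vanishes in degrees $0$ and $1$. So local parameters at $s$ form a regular sequence on it, and it is flat over $S$. Conversely, a flat extension has the same vanishing, so it equals $j_*E$. The determinant condition and the trivialization of $\lambda$ extend across $s$. ∎

### Modifications

Let $E$ be a quasimap from $\mathbb P^1$, and let $i:C\times\{s\}\to C\times\mathbb P^1$ be a fibre. Given $0\to F\to i^*E\to G\to0$, put
$$E'=\ker(E\to i_*G).$$
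This sheaf is torsion-free, hence flat over $\mathbb P^1$. The fibre has trivial normal bundle, so the Tor sequence gives
$$0\to G\to i^*E'\to F\to 0.\tag{3}$$

After a twist by $\mathcal O_{\mathbb P^1}(ms)$ that restores the trivialization of $\lambda$, the sheaf $E'$ is a quasimap that agrees with $E$ away from $s$. Since $\chi(G\otimes V_0)=-\theta(F)$,
$$\deg E'=\deg E-\theta(F).$$
Modifying again along (3) gives $E\otimes\mathcal O_{\mathbb P^1}(-s)$ up to twist, which is the original quasimap. By the fibrewise flatness criterion, all this works in families.

Degrees of quasimaps are nonnegative. Indeed, by Faltings' criterion [F] there is a bundle $V$, numerically a multiple of $V_0$, such that $E\otimes V$ has no cohomology on a general fibre. Then $\det R\Gamma(E\otimes V)^{-1}$ has a nonzero section on $\mathbb P^1$.

Hence Langton's procedure [L] of modifying at base points along subsheaves with $\theta(F)>0$ terminates. It ends at $f^{\rm reg}$. In particular, a quasimap of degree zero is a constant map to $M$.

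**Lemma 4.** *The space $Q_k$ of degree $k$ quasimaps from $\mathbb P^1$ is projective, and quasi-smooth of virtual dimension $\dim M+2k$.*

*Proof.* Its objects have no automorphisms, and its tangent complex is $R\Gamma(f^*T_{\mathfrak X})$. Every object arises from a morphism to $M$ of degree at most $k$ by at most $k$ modifications, along subsheaves in finitely many numerical classes. So $Q_k$ is an algebraic space of finite type.

Over a discrete valuation ring, a quasimap on the generic fibre extends uniquely to the complement of finitely many points of the special fibre, because $M$ is projective. Lemma 3 then gives properness.

The family is bounded and stable on a general fibre. Its members are therefore slope-stable for the polarization $H+N[C\times\mathrm{pt}]$, with $H$ ample and $N\gg0$. So $Q_k$ is finite over a Gieseker moduli space. ∎

For $P\in H^*(\mathfrak X)$, put
$$\langle P\rangle=\sum_kq^k\int_{[Q_k]^{\rm vir}}\mathrm{ev}_s^*P .$$
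The class $\mathrm{ev}_s^*P$ does not depend on $s\in\mathbb P^1$. These numbers are algebraic Donaldson invariants of $C\times\mathbb P^1$.

**Proposition 5.** *$\langle [a,b]\,P\rangle=0$ for all $a,b,P$.*

*Proof.* Let $Z_k(\alpha)=Q_k\times_{\mathrm{Coh}_\nu}\mathfrak F_{\alpha,\beta}$, formed using $\mathrm{ev}_0$. It is projective and quasi-smooth. By base change,
$$\int_{[Q_k]^{\rm vir}}\mathrm{ev}_0^*(a*b)\,\mathrm{ev}_\infty^*P=\int_{[Z_k(\alpha)]^{\rm vir}}a(F)\,b(G)\,\mathrm{ev}_\infty^*P .$$
Modification at $0$ is an isomorphism of the underlying schemes $Z_k(\alpha)\cong Z_{k-\theta(\alpha)}(\beta)$. It exchanges subsheaf and quotient and preserves $\mathrm{ev}_\infty$. It remains to match the virtual classes.

By Siebert's formula [S, Thm. 4.6], the virtual class of a projective scheme depends only on the scheme and the K-class of the virtual tangent complex. Write $\chi$ and $\chi_C$ for the K-classes of $R\mathrm{Hom}$ along $C\times\mathbb P^1$ and along $C$. The fibre has trivial normal bundle, so
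$$\chi(E,i_*G)=\chi_C(F+G,G),\qquad \chi(i_*G,E)=-\chi_C(G,F+G),\qquad\chi(i_*G,i_*G)=0 .$$
Substituting $E'=E-i_*G$ gives
$$-\chi(E',E')+\chi_C(G,F)=-\chi(E,E)+\chi_C(F,G).$$
Up to the same trivial summands, these are the two virtual tangent classes. ∎

## 4. Comparison with Gromov–Witten theory

**Proposition 6.** *There is a surjective homomorphism of graded $\mathbb C[q]$-algebras $\kappa:H^*(\mathfrak X)[q]\to QH^*(M)$ with $\kappa(P)\equiv P|_M \pmod q$ and $\langle P\rangle=\int_M\kappa(P)$.*

### 4.1. Definition of $\kappa$

Let $\mathbb G_m$ act on $\mathbb P^1$ fixing $0$ and $\infty$, with tangent weight $z$ at $\infty$. A fixed quasimap has constant $f^{\rm reg}$ and base points only at $0$ and $\infty$.

Let $\mathcal F_k\subset Q_k^{\mathbb G_m}$ be the locus where $\infty$ is not a base point. It is open and closed in the fixed locus, because the weight of $\Theta$ at $\infty$ is, up to sign, the degree lost there in passing to $f^{\rm reg}$. Put
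$$I(P)=\sum_kq^kI_k(P),\qquad I_k(P)=\mathrm{ev}_{\infty*}\frac{\mathrm{ev}_0^*P\cap[\mathcal F_k]^{\rm vir}}{e(N^{\rm vir})}\in H^*(M)[z^{\pm1}].$$
The map $\mathrm{ev}_0:Q_k\to\mathfrak X$ is invariant, so $\mathrm{ev}_0^*P$ is canonically an equivariant class. Extend $I$ linearly over $\mathbb C[q,z]$.

We have $I_0(P)=P|_M$ and $\deg I_k(P)=\deg P-2k$. In particular,
$$I_k(1)=O(z^{-2})\qquad(k>0).\tag{4}$$

Fix a graded linear section of the surjection $H^*(\mathfrak X)\to H^*(M)$. Use it to cancel the positive powers of $z$ in $I(P)$, order by order in $q$. This produces $\widehat P\in P+qzH^*(\mathfrak X)[q,z]$ with
$$I(\widehat P)=\kappa(P)+O(1/z),$$
and this equation defines $\kappa$. The map $\kappa$ is graded and $\mathbb C[q]$-linear. It reduces to restriction modulo $q$, so it is surjective. Also $\kappa(1)=1$.

We will prove
$$\langle P_1P_2P_3\rangle=\int_M\kappa(P_1)\star\kappa(P_2)\star\kappa(P_3).\tag{5}$$
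Proposition 6 follows by comparing the triples $(P_1,P_2,P_3)$ and $(P_1P_2,1,P_3)$ and using Poincaré duality.

### 4.2. A degeneration of $Q_k$

Fix distinct points $s_1,s_2,s_3\in\mathbb P^1$. Let $\mathcal W_k$ parametrize the following data:

* a nodal genus zero curve $\Sigma$ with smooth markings $m_1,m_2,m_3$;
* a degree one map $u:\Sigma\to\mathbb P^1$ with $u(m_i)=s_i$;
* a section $\sigma$ of $\mathcal N=K_\Sigma^{-1}\otimes u^*K_{\mathbb P^1}$, where $K_\Sigma$ is the dualizing sheaf;
* a quasimap $f:\Sigma\to\mathfrak X$ of degree $k$.

We impose two open conditions:

1. $\sigma$ is nonzero at every marking and every base point.
2. The automorphism group is finite. Equivalently, each $u$-contracted component on which $f$ has degree zero has a marking or at least three nodes.

Then $\mathcal W_k$ is a quasi-smooth Deligne–Mumford stack. It has finite type by Lemma 4, since the number of components of $\Sigma$ is bounded.

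The constant $t=du(\sigma)\in H^0(\Sigma,\mathcal O)$ defines a map $t:\mathcal W_k\to\mathbb A^1$. Where $t\ne0$, no component is contracted, and $\mathcal W_k$ is $Q_k\times\mathbb G_m$.

Suppose $t=0$. Then $\sigma$ vanishes on the *root*, the component not contracted by $u$. On a contracted component with $v$ nodes, $\mathcal N$ has degree $2-v$. Moving outward from the root, we see that $\sigma$ can be nonzero only on components with one node. We call these the *scaled leaves*.

A scaled leaf is $\mathbb A^1\cup\infty$, with the node at $\infty$ and $\sigma=\partial_w$. Each marking lies on its own scaled leaf. On the union $\Sigma^0$ of the other components, $(u,f)$ is a stable map to $\mathbb P^1\times M$, marked by the attaching nodes.

**Lemma 7.** *The map $t$ is proper.*

*Proof.* We check the valuative criterion over a complete discrete valuation ring $O$, allowing finite extensions. If $t$ is a unit, use Lemma 4. Otherwise there are two cases.

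(a) If $t\ne0$, the generic curve is $\mathbb P^1$. By a *disc* we mean either the root, corresponding to the model $\mathbb P^1_O$, or a closed non-archimedean disc inside a residue class. Its *size* is its radius divided by $|t|$.

(b) If $t=0$, the stable map on $\Sigma^0$ extends uniquely, and it remains to extend each scaled leaf. A *disc* is then a closed disc in the coordinate $w$, and its *size* is its radius.

In both cases, nodal models correspond to finite nonempty sets of discs closed under joins, containing the root in case (a). The join of two discs is the smallest disc containing both. On the component of a disc of size $\varrho$, the section $\sigma$ has norm $1/\varrho$. So $\sigma$ extends to the model exactly when all sizes are at least $1$. It is then nonzero exactly on the components of size $1$.

Call a disc *active* if $f^{\rm reg}$ has nonconstant reduction on it. By stable reduction for maps to $M$, there are finitely many active discs. Moreover, $f^{\rm reg}$ extends across a closed point of a model exactly when no active disc specializes to that point. Call *special* the markings, the base points, and the active discs of size less than $1$.

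Let $\mathcal D$ be the join-closure of the following discs: the root in case (a), the active discs of size at least $1$, and the discs of size $1$ containing something special.

*Existence.* In the model $\mathcal D$, the special objects specialize to finitely many smooth points on components of size $1$. The map $f$ extends away from these points, and Lemma 3 extends it across them. The base points of the special fibre are the specializations of the base points and of the small active discs. So condition 1 holds. Every non-root disc of $\mathcal D$ is active, or carries a marking or base point, or is the join of two smaller discs of $\mathcal D$. So condition 2 holds.

*Uniqueness.* Let $\mathcal D'$ be the model of any extension. A base point, or an active disc not in $\mathcal D'$, specializes to a base point. By condition 1, each such object and each marking lies inside a disc of $\mathcal D'$ of size $1$. Hence $\mathcal D\subset\mathcal D'$.

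A minimal element of $\mathcal D'\setminus\mathcal D$ would give an unmarked component of degree zero with at most two nodes, contradicting condition 2. So $\mathcal D'=\mathcal D$. The quasimap on this model is unique by the separatedness of $M$ and Lemma 3. ∎

### 4.3. Proof of (5)

Let $\mathbb G_m$ scale $\sigma$ with weight $z$. The derived fibre $\mathcal W_{k,0}=\{t=0\}$ is proper, so each $q$-coefficient of
$$S(z)=\sum_kq^k\int_{[\mathcal W_{k,0}]^{\rm vir}}\prod_{i=1}^3\mathrm{ev}_{m_i}^*\widehat P_i$$
is a polynomial in $z$. Lemma 7 and deformation invariance give $S(0)=\langle P_1P_2P_3\rangle$.

We compute $S(z)$ by virtual localization, in the form valid for all quasi-smooth Deligne–Mumford stacks [AKLPR]. An object is fixed exactly when each scaled leaf, with its quasimap and marking, is invariant under dilation about some point. The tangent weight at the node of the leaf is then $z$. So the fixed loci are
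$$\Big(\overline{\mathcal M}\times_{M^{3+l}}\prod_{i=1}^{3+l}\mathcal F_{k_i}\Big)\Big/S_l,\qquad k_i>0\ \text{ for }i>3 .$$
Here $l$ is the number of unmarked scaled leaves. The space $\overline{\mathcal M}$ parametrizes $(3+l)$-pointed stable maps to $\mathbb P^1\times M$ of degree $(1,k-\sum k_i)$ whose first three points lie over $s_1,s_2,s_3$.

Normalize $\Sigma$ at the attaching nodes. On each leaf, rescaling $\sigma$ cancels the dilation automorphism. The remaining fixed part of the tangent complex of $\mathcal W_{k,0}$ is the tangent complex of the fibre product above. The moving part has three pieces:

* the virtual normal bundles of the $\mathcal F_{k_i}$;
* minus $l$ lines of weight $-z$, from translations of the unmarked leaves;
* a class of weight $z$, made of the $3+l$ node smoothings, plus $R\Gamma(\Sigma^0,\mathcal N)$, minus the line of $t$.

The last piece has rank zero, because $\chi(\Sigma^0,\mathcal N)=1-(3+l)$. Its Euler class is therefore $1+O(1/z)$. The last two pieces are pulled back from $\overline{\mathcal M}$. For an unmarked leaf, $z$ is also shifted by a nilpotent class from $\mathbb P^1$, which does not affect orders in $z$.

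Now integrate over the $\mathcal F_{k_i}$ and sum over degrees. The $i$-th marked leaf contributes $I(\widehat P_i)=\kappa(P_i)+O(1/z)$. By (4), each unmarked leaf contributes $O(z)\cdot O(z^{-2})=O(1/z)$. So only $l=0$ survives as $z\to\infty$.

By the product formula [B], the $l=0$ integrals are the three-point invariants of $M$. Thus $S(z)$ equals the right side of (5) plus $O(1/z)$. Being polynomial in $z$, it is constant. This proves (5) and Proposition 6. ∎

**Lemma 8.** *If $\deg P\le n$ and $\deg P<(n-1)(g-1)+1$, then $\kappa(P)=P|_M$.*

*Proof.* We show that $I_k(P)=O(1/z)$ for $k>0$. A coefficient of a nonnegative power of $z$ has degree at most $\deg P-2k$, so we may assume $k<n$.

Consider the last modification leading from a point of $\mathcal F_k$ to its constant regularization. By (3), the bundle at $\infty$ has a subsheaf $G$ with $-k\le\theta(G)<0$. As $k<n$, the rank of $G$ is neither $0$ nor $n$. By (2), such bundles form a locus of codimension at least $(n-1)(g-1)-k$. This exceeds $\deg P-2k$, and $I_k(P)$ is supported on that locus. ∎

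### 4.4. Proof of Theorem B

Twisting by a line bundle with first Chern class $v$ defines maps $\tau_v:H_\alpha\to H_\alpha[v]$ compatible with both products. Define a ring homomorphism
$$\iota:H_\nu\to H^*(\mathfrak X),\qquad \iota(P)=\tau_v(P)\big|_{v=-a_1/n}.$$
It kills $a_1$ and the $b_1^j$. For $2\le r\le n$, it sends $a_r,b_r^j,f_r$ to classes restricting to the Atiyah–Bott generators on $M$.

The coefficients of $\tau_v[a,b]$ are sums of commutators. By Propositions 5 and 6 and Poincaré duality, $\kappa\iota$ therefore kills every $[a,b]$. So $\kappa\iota$ induces a surjection from the quotient in Theorem B onto $QH^*(M)$.

Modulo $q$ this map is an isomorphism, by Lemma 1 and the second fact in §2. Since $QH^*(M)$ is free over $\mathbb C[q]$, the kernel $N$ satisfies $N=qN$. The grading forces $N=0$. ∎

## 5. Computing the commutators

For a family $E$ of rank $r$, put $Y_E(w)=\sum_ic_i(E)w^{r-i}$. We write $\operatorname{Res}_w$ for the coefficient of $w^{-1}$, and $[\ \ ]_-$ for the part with negative exponents.

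### 5.1. Torsion sheaves

We have $\mathrm{Coh}_{(0,1)}=C\times B\mathbb G_m$ and $H_{(0,1)}=H^*(C)[w]$. Here $-w$ is the first Chern class of the line of sections of the universal torsion sheaf $\mathcal T$.

Quotients $E\to\mathcal T$ supported at $p$ are lines in $H^0$ of the derived fibre $E_p^\vee$. Subsheaves $\mathcal T\to E$ are lines in $H^0$ of $(E\otimes K_C^{-1})_p[-1]$. Over finite type open substacks, a two-term resolution of $E$ exhibits both flag stacks as zero loci of the expected codimension in projective bundles. For $h\in H_{(0,1)}$ and $r>0$, the projective bundle formula gives
$$\begin{aligned}(b*h)(E)&=(-1)^{r-1}\int_C\operatorname{Res}_w\frac{b(E-\mathcal T)\,h}{Y_E(w)},\\ (h*b)(E)&=\int_C\operatorname{Res}_w\,h\,b(E-\mathcal T)\,Y_E(w-K).\end{aligned}\tag{6}$$

From now on $E$ has class $\nu$. Put $Y=Y_E$, and let $\mathbf T$ be the polynomial part of $Y$. We use the notation of §1, keeping $a_1$ and $b_1^j$ until the end. By (6),
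$$[h,1]=\int_C\operatorname{Res}_w h\,\big(Y(w-K)+\mathfrak q/Y(w)\big).$$
Let $R$ be the quotient of $H_\nu[q]$ by these classes. Its defining relation is
$$Y(w)+\frac{\mathfrak q}{Y(w+K)}=\mathbf T(w).\tag{7}$$
This is a global form of Nekrasov's $qq$-character equation [Nek]. It expresses each $c_i$ with $i>n$ in terms of lower Chern classes. So $R$ is the free algebra over $\mathbb C[q]$ on the positive-degree Künneth components of $c_1,\dots,c_n$. The $H^0(C)$-component of $Y$ is $y$.

### 5.2. Rank one sheaves

For $a\in H_{(1,e)}$, put
$$\ell_e(a)=a*1\in R,\qquad r_e(a)=1*a\in R,$$
and extend both maps linearly over $H_\nu$. By Theorem B and Lemma 2, the remaining relations are $\ell_e=q^{ne-d}r_e$ for all $e$.

Let $\lambda_e$ denote either of the sequences $\ell_e$ and $q^{ne-d}r_e$. Write $F$ for the universal rank one sheaf. For $\Phi\in H_{(1,e)}\otimes H_{(0,1)}\otimes H_\nu$, both sequences satisfy
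$$\lambda_{e+1}\int_C\operatorname{Res}_w\frac{\Phi(F-\mathcal T,\mathcal T)}{Y_F(w)}=\lambda_e\int_C\operatorname{Res}_w\Phi(F,\mathcal T)\frac{Y(w-K)}{Y_F(w-K)},\tag{8}$$
$$\lambda_{e+1}\int_C\operatorname{Res}_w\Phi(F-\mathcal T,\mathcal T)\,Y_F(w-K)=\mathfrak q\,\lambda_e\int_C\operatorname{Res}_w\Phi(F,\mathcal T)\frac{Y_F(w)}{Y(w)}.\tag{9}$$

To see this, take $\Phi=a\otimes h$. The sheaf complementary to $F$ has rank $n-1$ and series $Y/Y_F$. Apply (6) to the following identities in $R$, where Koszul signs are understood.

| | (8) | (9) |
|---|---|---|
| for $\ell$ | $(a*h)*1=a*(h*1)$ | $(h*a)*1=q^n\,a*(1*h)$ |
| for $r$ | $q^n\,1*(a*h)=(h*1)*a$ | $1*(h*a)=(1*h)*a$ |

Let $\mathcal P_e$ be the Picard stack of degree $e$. By (6), the ideal $H_{(0,1)}*H_{(1,e-1)}$ contains all Künneth components of $c_i(F)$ for $i\ge2$. So $H_{(1,e)}$ is the sum of this ideal and $\det^*H^*(\mathcal P_e)$.

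Equation (9) expresses $\lambda_e(h*a)$ through values of $\lambda_{e-1}$ on classes of smaller degree, by the same formula for both sequences. By induction on degree, *it suffices to impose $\ell_e=q^{ne-d}r_e$ on $H^*(\mathcal P_e)$ for all $e$.*

Let $L$ be the universal line bundle on $\mathcal P_e\times C$, and put $l=c_1(L)$. For a class $\phi(L,p)$, define $\phi^\pm(L,p)=\phi(L(\pm p),p)$.

**Lemma 9.** *For $\phi\in H^*(\mathcal P_e\times C)$,*
$$\lambda_{e+1}\int_C\phi^-+\mathfrak q\,\lambda_{e-1}\int_C\phi^+=\lambda_e\int_C\phi\,\mathbf T(-l).$$

*Proof.* By (8), the first term equals $\lambda_e\int_C\phi\operatorname{Res}_vY(v)/Y_F(v)$. Since $Y_F(v)=v+l+[Y_F(v)]_-$,
$$\frac1{Y_F(v)}=\frac1{v+l}-\frac1{(v+l)Y_F(v)}\operatorname{Res}_w\frac{Y_F(w-K)}{v-w+K},$$
where the last denominator is expanded in $1/v$. The first summand contributes $\operatorname{Res}_vY(v)/(v+l)=\mathbf T(-l)$.

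For the second summand, put $F'=F-\mathcal T$ and $l'=c_1(F')$. At the support point of $\mathcal T$,
$$Y_F(v)=Y_{F'}(v)\frac{v-w}{v-w+K},\qquad l=l'-K.$$
So the subtracted term is the left side of (9), with $e-1$ in place of $e$ and
$$\Phi(F',\mathcal T)=\phi^+\operatorname{Res}_v\frac{Y(v)}{(v+l'-K)\,Y_{F'}(v)\,(v-w)}.$$

Since $n\geq2$, the series $Y_{F'}/Y$ has only negative exponents. Hence
$$\operatorname{Res}_w\frac{Y_{F'}(w)}{Y(w)(v-w)}=\frac{Y_{F'}(v)}{Y(v)}.$$
The right side of (9) is therefore $\mathfrak q\lambda_{e-1}\int_C\phi^+\operatorname{Res}_v(v+l'-K)^{-1}=\mathfrak q\lambda_{e-1}\int_C\phi^+$. ∎

### 5.3. Solving the recursion

Write $-l=x+\eta-e\omega$, so that $H^*(\mathcal P_e)=\bigwedge[\xi]\otimes\mathbb C[x]$. There is a Laurent series $\Psi_e$ in $1/x$, unique modulo polynomials, such that
$$\lambda_e(\phi)=\operatorname{Res}_x\int_{\rm Jac}\phi\,\Psi_e.$$

The substitution $L\mapsto L(\pm p)$ translates $x$ by $\mp\omega$ and translates the $\xi_j$ by a basis of $H^1(C)$. It preserves $\operatorname{Res}_x\int_{\rm Jac}$. So Lemma 9 is the Baxter-type equation
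$$\Psi_{e+1}^++\mathfrak q\Psi_{e-1}^-\equiv\mathbf T(-l)\Psi_e\pmod{\text{polynomials in }x}.\tag{10}$$

**Two exact solutions.** Let $\psi_e$ be the Euler class of $R\mathrm{Hom}(L,E\otimes K_C)$, expanded in $1/x$. It is monic of degree $d-ne+n(g-1)$. The exact sequences for $L(-p)\subset L\subset L(p)$ give
$$\psi_{e-1}^-=Y(-l)\,\psi_e,\qquad\psi_{e+1}^+=\psi_e/Y(K-l).\tag{11}$$
By (7), the sequence $\mathfrak q^e\psi_e$ satisfies (10) with equality.

So does $\psi_e^\vee=\Delta(x)^{g-1}/\psi_e$. Indeed, the left side of (10) divided by $\psi^\vee_e$ is
$$Y(K-l)\Big(1-\frac{K\Delta'}{2\Delta}\Big)+\frac{\mathfrak q}{Y(-l)}\Big(1+\frac{K\Delta'}{2\Delta}\Big).$$
By (7), this differs from $\mathbf T(-l)$ by $K\big((y-\bar y)'-(y-\bar y)\Delta'/2\Delta\big)$. The difference vanishes because $y-\bar y=\sqrt\Delta$.

**Lemma 10.** *The functional $\ell_e$ is represented by $\psi_e^\vee$, and $r_e$ is represented by $-(-1)^{ne-d+n(g-1)}\psi_e$.*

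*Proof.* Represent $\ell_e$ by a series $\Psi_e$ with only negative exponents. By (2), it is homogeneous of degree $ne-d+n(g-1)$, as is $\psi_e^\vee$. No nonzero polynomial has negative degree, so (10) is an equality for $e\ll0$.

Put $\mu_e=\Psi_e/\psi_e^\vee$ and $D_e=\mu_{e+1}^+-\mu_e$. For $e\ll0$ we obtain
$$(\psi^\vee_{e+1})^+D_e=\mathfrak q\,(\psi^\vee_{e-1})^-D_{e-1}^- .$$
The series $\psi^\vee_e$ are invertible over $R$. By iteration, $D_e$ is divisible by every power of $q$, so it is zero.

The $H^0$, $H^1$ and $H^2(C)$-components of $D_e=0$ show in turn that $\mu_e$ is independent of $e$, of $\xi$ and of $x$. Being of degree zero, it is a number $\mu$. The $H^0(C)$-component of (10) is
$$\Psi_{e+1}+\mathfrak q\Psi_{e-1}\equiv T\Psi_e,\tag{12}$$
and it propagates $\Psi_e\equiv\mu\psi_e^\vee$ to all $e$.

The argument for $r_e$ is symmetric. Its series has negative degree for $e\gg0$. Write that series as $(-1)^{ne}\mu_e\psi_e$. Then $\psi_{e-1}^-D_{e-1}^-=\mathfrak q\psi_{e+1}^+D_e$ for $e\gg0$, and again $\mu_e$ is a constant. Use (12), with $q$ inverted, to propagate to all $e$.

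It remains to find the two constants. We evaluate at a fixed vector bundle $E$.

For $e\ll0$, the rank one subsheaves of $E$ form a $\mathbb P^{N-1}$-bundle over $\mathrm{Pic}^e$, with $N=\chi(L,E)$. The class $x$ is its hyperplane class. So $\ell_e([\mathrm{pt}]x^{N-1})=1$. Since $\psi_e^\vee=x^{-N}+\cdots$, we get $\mu=1$.

For $e\gg0$, put $N=\chi(E,L)=ne-d-n(g-1)$. Sending a rank one quotient $E\to F$ to the induced map $E\to\det F$ defines a morphism from the Quot scheme to a $\mathbb P^{N-1}$-bundle over $\mathrm{Pic}^e$. It is an isomorphism over the dense open set of surjections. The dimension of the target equals the virtual dimension of the source. So the virtual class pushes forward to the fundamental class. Now $-x$ is the hyperplane class, and $r_e([\mathrm{pt}]x^{N-1})=(-1)^{N-1}$. Since $\psi_e=x^{-N}+\cdots$, this gives the stated constant. ∎

### 5.4. Proof of Theorem A

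Grothendieck–Riemann–Roch gives
$$\psi_0'/\psi_0=\int_C\log Y(x+\eta)+(g-1)y'/y .$$
Let $\mathbf y=x^n+\cdots$ solve $\mathbf y+\mathfrak q/\mathbf y=\mathbf T$. By (7), $\log Y=\log\mathbf y-K\bar y'/\sqrt\Delta$. Also $y'/y=(y'+\bar y')/\sqrt\Delta$. Therefore
$$\psi_0'/\psi_0=(g-1)\Delta'/2\Delta+\int_C\log\mathbf y(x+\eta).$$
Expand the last term in $\delta$, using $d\log y/dT=1/\sqrt\Delta$ and $\delta^3=0$. The result is (1), so $\psi_0=\psi$. By (11), $\psi_{-j}=y^j\psi$.

By Lemma 10, the relation $\ell_e=q^{ne-d}r_e$ on $H^*(\mathcal P_e)$, with $e=-j$, says exactly that
$$A_j=y^j\psi+\bar y^j\bar\psi$$
is a polynomial in $x$. Since $A_{j+1}+\mathfrak qA_{j-1}=TA_j$, the cases $j=0,1$ imply all the others once $q$ is inverted.

Finally, $R/(a_1,b_1^j)=\mathbb A[q]$. Theorem B and Lemma 2 now give the presentation. Lemma 8 identifies the images of all generators except $a_n$ when $g=2$. ∎

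## 6. The spectrum: proof of Theorem C

**Part 1.** At a point of the spectrum the odd generators vanish. Write $\mathbf T=T+\mathsf F\omega$, where $\mathsf F=dx^{n-1}+f_2x^{n-2}+\dots+f_n$, and write $\eta^2=-2\vartheta\omega$. Then (1) gives
$$\psi=\psi_\circ\exp(-\vartheta T'/\sqrt\Delta),\qquad\frac{\psi_\circ'}{\psi_\circ}=(g-1)\frac{\Delta'}{2\Delta}+\frac{\mathsf F}{\sqrt\Delta}.\tag{13}$$
Put $\bar\psi_\circ=c\Delta^{g-1}/\psi_\circ$. If the relations hold, then
$$V=\psi_\circ+\bar\psi_\circ,\qquad U=\sqrt\Delta\,(\psi_\circ-\bar\psi_\circ)=2(y\psi_\circ+\bar y\bar\psi_\circ)-TV$$
are monic polynomials of the stated degrees. They satisfy $U^2-\Delta V^2=-4c\Delta^g$.

Conversely, take a solution $(T,U,V)$. The polynomial $\Delta$ is not a square, since $(T-S)(T+S)=4\mathfrak q$ has no polynomial solution $S$. So $\mathcal O=\mathbb C[x,\sqrt\Delta]$ is the coordinate ring of an integral curve. Put
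$$\varphi=(U+V\sqrt\Delta)/2,\qquad\psi_\circ=\varphi/\sqrt\Delta.$$
The Pell equation says that $\bar\psi_\circ$ is the Galois conjugate of $\psi_\circ$.

Define $\mathsf F$ by (13), so that $\mathsf F=\frac12\sqrt\Delta\,\big(\log(\psi_\circ/\bar\psi_\circ)\big)'$. This is invariant under conjugation, so it is rational in $x$. It is regular away from the roots $x_0$ of $\Delta$, and is $O(|x-x_0|^{-1/2})$ near them. Hence it is a polynomial, and its leading term is $dx^{n-1}$.

The relations of Theorem A now say that $\varphi\,(T'/\sqrt\Delta)^k\in\mathcal O$ for $0\le k\le g$. We check this at each root $x_0$ of $\Delta$.

* At a simple root, the curve is smooth, $\varphi$ vanishes to order $g$, and $T'/\sqrt\Delta$ has a simple pole.
* At a multiple root, $\varphi$ lies in the maximal ideal $(x-x_0,\sqrt\Delta)$. Locally, $(x-x_0)T'$ is a unit times $\Delta$, and $T'(x_0)=0$. So multiplication by $T'/\sqrt\Delta$ preserves this ideal.

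This proves the bijection. By (13), $V=x^{\deg V}(1-f_2/x+\cdots)$. Since $c_1(M)=2nf_2$, the eigenvalue formula follows.

**Part 2.** For each $n$-th root of unity $\rho$, fix $\Lambda$ with $\Lambda^2=-q\rho$. Put $\zeta=e^{\pi i/n}$. For the corresponding Chebyshev polynomial $T$, the curve has normalization $x=w+\Lambda^2/w$. It has $n-1$ nodes, over $x_j=\Lambda(\zeta^j+\zeta^{-j})$.

For a solution, $\psi_\circ/\Delta^{(g-1)/2}$ has constant norm. Its zeros and poles lie over infinity and the roots of $\Delta$. Hence
$$\psi_\circ=\Delta^{(g-1)/2}\,w^d\prod_{j=1}^{n-1}\Big(\frac{w-\Lambda\zeta^j}{w-\Lambda\zeta^{-j}}\Big)^{k_j},\qquad k_j\in\mathbb Z .$$
The function $\varphi$ has orders $g\pm k_j$ on the two branches of the $j$-th node. So it lies in $\mathcal O$ exactly when all $|k_j|\le g-1$.

Conjugation is $w\mapsto\Lambda^2/w$, so the norm of $\psi_\circ$ is $(-1)^{g-1}\Lambda^{2d}\zeta^{2\sum jk_j}\Delta^{g-1}$. This equals $c\Delta^{g-1}$ exactly when
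$$\rho^d=(-1)^{(n-1)(g-1)}\zeta^{-2\sum jk_j}.$$
The right side is an $n$-th root of unity, so each $k$ determines a unique $\rho$. This gives $(2g-1)^{n-1}$ distinct points, at which
$$c_1(M)=4ni\Lambda\sum_jk_j\sin(\pi j/n).$$

Now suppose all $|k_j|=g-1$. We show that the even and odd tangent spaces vanish, so that the local ring is $\mathbb C$. At each node, work on the branch where $\psi_\circ$ is a unit. There $\bar\psi_\circ$ vanishes to order $2g-2\ge2$, and $\mathsf F/\sqrt\Delta\sim-(g-1)/(x-x_j)$.

An even tangent vector is a pair $(\dot T,\dot{\mathsf F})$ of polynomials of degree at most $n-2$. The variation $\dot\psi_\circ$ is a rational function on the curve, by the formula for $\psi_\circ$ in terms of $U$ and $V$.

If $\dot T(x_j)\neq0$, then $\dot\Delta/\Delta\sim\epsilon(x-x_j)^{-2}$ with $\epsilon\ne0$. By (13),
$$(\dot\psi_\circ/\psi_\circ)'\sim-\tfrac12(g-1)\epsilon\,(x-x_j)^{-3}.$$
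So $\dot\psi_\circ$ has a double pole, while the variation of $\bar\psi_\circ$ is regular. This contradicts the fact that $\dot V$ is a polynomial. Thus $\dot T$ vanishes at all $n-1$ nodes, and $\dot T=0$.

It follows that $\dot{\mathsf F}\,dx/\sqrt\Delta=d(\dot\psi_\circ/\psi_\circ)$ has no residues. Hence $\dot{\mathsf F}(x_j)=0$ for all $j$, and $\dot{\mathsf F}=0$.

An odd tangent vector consists of polynomials $B_i=\sum_r\dot b_r^ix^{n-r}$ of degree at most $n-2$. The part of the first relation that is linear in $\xi$ says that $(\psi_\circ-\bar\psi_\circ)B_i/\sqrt\Delta$ is a polynomial. Therefore $B_i(x_j)=0$ for all $j$, and $B_i=0$.

**Part 3.** Take $n=3$, $d=1$, $g=2$ and $q=-1$, so that $\mathfrak q=1$ and $c=-1$. With $s=x-\frac13$, put
$$T=s^3+s^2+2=x^3-\tfrac13x+\tfrac{56}{27},\qquad V=(s+1)(s^3+s^2+4),\qquad U=s(s^2+s+2)V .$$
Then $\Delta=s^2V$ and $(s^2+s+2)^2-V=4s^2$. Hence
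$$U^2-\Delta V^2=4s^4V^2=4\Delta^2 .$$
The roots of $V$ in $x$ sum to $-2/3$. So this solution has $a_2=-1/3$ and $c_1(M)=-4$.

For odd $n$, the substitution $(U,V)\mapsto(\Delta V,U)$ turns a genus $g$ solution into a genus $g+1$ solution with the same $T$ and $f_2$. Finally, multiplying each eigenvalue of degree $j$ by $(\pm i)^j$ passes from $q=-1$ to $q=1$. This gives $a_2=1/3$ and $c_1(M)=\pm4i$. ∎

**Remark.** At every point of the spectrum the Seiberg–Witten curve is singular. Otherwise $\psi_\circ/\Delta^{(g-1)/2}$ and $y$ would show that the difference of its two points at infinity is both $d$-torsion and $n$-torsion, on a smooth curve of genus $n-1>0$. For $n=2$, all solutions are therefore of Chebyshev type. At $q=1$, the pair $(2f_2,-4a_2)$ takes the values $(4k,-8)$ for $k\equiv g-1\pmod 2$ and $(4ik,8)$ for $k\equiv g \pmod 2$, with $|k|\le g-1$. This agrees with Muñoz's presentation [M].
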